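\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Var}[1]{\mathcal{#1}}
\newcommand{\vect}[1]{\mathbf{#1}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Gr}{\operatorname{Gr}}

\title[Generic identifiability in every subgeneric rank]{Generic identifiability of high-order complex tensors in every subgeneric rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chiantini, Ottaviani, and Vannieuwenhoven verified by computer that, apart from a short list of exceptions, a generic complex tensor of subgeneric rank with at most $15000$ entries has a unique rank decomposition. We prove the same statement for all formats $n_1\ge\cdots\ge n_d\ge2$ with $n_5\cdots n_d\ge4096$. In particular, generic identifiability is settled for every subgeneric rank in every format of order at least $16$: the only exceptions are the known unbalanced ones. The result includes the largest subgeneric rank and places no restriction on the relative sizes of the factors. The proof shows, by a symmetric degeneration, that the contact locus of a general tangent hyperplane consists of linear spaces. It uses no computer calculation.
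\end{abstract}

\maketitle

\section{Introduction}
The \emph{rank} of a tensor $\mathfrak{A}\in\C^{n_1}\otimes\cdots\otimes\C^{n_d}$, where $n_1\ge\cdots\ge n_d\ge2$, is the least $r$ for which one can write
\begin{equation}\label{eq:cpd}
\mathfrak{A}=\sum_{i=1}^r \vect{a}_i^1\otimes\cdots\otimes\vect{a}_i^d,\qquad \vect{a}_i^k\in\C^{n_k}.
\end{equation}
The tensor is \emph{$r$-identifiable} if the summands in \eqref{eq:cpd} are unique up to order. This property allows the summands to be interpreted, for instance as the components of a mixture. A format is \emph{generically $r$-identifiable} if the sum of $r$ general rank-$1$ tensors is $r$-identifiable. Set
\[
\Pi=\prod_{i=1}^d n_i,\qquad \Sigma=\sum_{i=1}^d(n_i-1),\qquad \underline{r}=\left\lceil\frac{\Pi}{\Sigma+1}\right\rceil-1.
\]
The ranks $r\le\underline{r}$ are called \emph{subgeneric}. Counting parameters rules out generic identifiability for larger $r$, except possibly for $r=\underline{r}+1$ when $\Sigma+1$ divides $\Pi$. Such formats are called \emph{perfect}.

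The classical uniqueness results are due to Kruskal \cite{Kruskal} and Strassen \cite{Strassen}. Bocci, Chiantini, and Ottaviani \cite{BCO} collected the known failures of generic identifiability in subgeneric rank for $d\ge3$, and conjectured that there are no others. These are the formats $(4,4,3)$, $(4,4,4)$, $(6,6,3)$, $(n,n,2,2)$, and $(2,2,2,2,2)$, each in one rank, and the \emph{unbalanced} cases
\begin{equation}\label{eq:unbalanced}
n_1>\prod_{i=2}^d n_i-\sum_{i=2}^d(n_i-1)\quad\text{and}\quad r\ge\prod_{i=2}^d n_i-\sum_{i=2}^d(n_i-1).
\end{equation}
Chiantini, Ottaviani, and Vannieuwenhoven \cite[Theorem 1.1]{COV} proved the conjecture by computer for $\Pi\le15000$, a range containing no format of order above $13$.

The general bounds for larger formats stop short of $\underline{r}$. Those of \cite{BCO} cover a fraction of the subgeneric ranks. Casarotti and Mella \cite{CM}, and then Massarenti and Mella \cite[Theorem 1.5]{MM}, deduced identifiability from nondefectivity. By the latter result, generic $r$-identifiability holds if $(r+1)(\Sigma+1)\le\Pi$ and the $(r+1)$-secant variety has the expected dimension. With the nondefectivity theorem of Taveira Blomenhofer and Casarotti \cite{TBC}, this covers all $r\le\Pi/(\Sigma+1)-\Sigma-2$. Outside perfect formats, however, this criterion cannot reach $r=\underline{r}$ even when all secant dimensions are known.

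Our main result covers the whole subgeneric range.

\begin{theorem}\label{main}
Let $d\ge5$ and $n_1\ge\cdots\ge n_d\ge2$, and assume that
\[
n_5n_6\cdots n_d\ge4096.
\]
Then the format $(n_1,\ldots,n_d)$ is generically $r$-identifiable for every $r\le\underline{r}$, unless \eqref{eq:unbalanced} holds.
\end{theorem}

Identifiability fails under \eqref{eq:unbalanced} by \cite[Corollary 8.4]{BCO}, so the exception is necessary. The hypothesis of the theorem is automatic for $d\ge16$.

\begin{corollary}
The conjecture of \cite{BCO} holds for all tensors of order $d\ge16$: for $r\le\underline{r}$, such a format is generically $r$-identifiable if and only if \eqref{eq:unbalanced} fails.
\end{corollary}

We do not prove the conjecture in full. Theorem \ref{main} says nothing about orders $3$ and $4$, nor about formats with $n_5\cdots n_d<4096$.

The proof starts from the observation of Chiantini and Ciliberto \cite{CC} that contact loci have small linear span. As Bocci and Chiantini did for binary tensors \cite{BC}, we show that the span is too small for these loci to be nonlinear. We estimate it by distributing the points over the coordinate slices of the largest factor, following Abo, Ottaviani, and Peterson \cite{AOP}. At rank $\underline{r}$ some slices usually receive one point too many, and this rounding is the main obstacle. We overcome it with two new ingredients. A symmetric choice of the degeneration forces an overfull slice to contain tangent directions at many further points. A general position statement then shows that these directions more than compensate for the loss.

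Section \ref{sec:criterion} reduces the theorem to the linearity of a contact locus. Section \ref{sec:independence} contains auxiliary nondefectivity results, and section \ref{sec:position} the general position statements. These yield an expansion property in section \ref{sec:expansion}, from which Theorem \ref{main} is deduced in section \ref{sec:linearity}. Section \ref{sec:conclusions} describes what remains open.

\paragraph{Notational conventions}
Let $V_i=\C^{n_i}$. The Segre variety of $V_k\otimes\cdots\otimes V_d$ is denoted by $\Var{S}_k$; it has dimension $\Sigma_k=\sum_{i\ge k}(n_i-1)$ and spans a vector space of dimension $\Pi_k=\prod_{i\ge k}n_i$. We write
\[
A=V_1,\quad B=V_2,\quad U=V_2\otimes\cdots\otimes V_d,\quad Y=\Var{S}_2,\quad \Var{S}=\Var{S}_1=\Pj A\times Y,
\]
with projection $\pr\colon\Var{S}\to Y$, and
\[
a=n_1,\quad b=n_2,\quad u=\Pi_2,\quad m=\Sigma_2,\quad z=\Sigma_3,\quad e=\Sigma+1=a+m.
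\]
Points are identified with representing vectors, and the $\vect{e}_k$ are standard basis vectors. For a point $y$ of a Segre variety, $\T_y\subset\T_y^2$ are the affine tangent space and second osculating space. They are spanned by the rank-$1$ tensors differing from $y$ in at most one, respectively two, factors. Subspaces are \emph{independent} if their sum is direct. We often use that general points of a Segre variety are independent modulo a given subspace, as long as the ambient dimension permits. The hypothesis $\Pi_5\ge4096$ is in force throughout.

\section{A criterion in terms of contact loci}\label{sec:criterion}
We need the generalized trisecant lemma \cite[Proposition 2.6]{CC}: if $X$ is an irreducible nondegenerate projective variety and $r\le\operatorname{codim}X$, then the span of $r$ general points of $X$ contains no other point of $X$.

Suppose that $r\le\underline{r}$ and that \eqref{eq:unbalanced} fails. Then $r\le u-m-1=\operatorname{codim}Y$, because $a\le u-m$ implies $au/e\le u-m$. If $r\le a$, a general tensor $\sum_{i\le r}\alpha_i\otimes y_i$, viewed as a map $A^*\to U$, has image $\langle y_1,\ldots,y_r\rangle$, so it is identifiable by the trisecant lemma. Moreover, generic $r$-identifiability implies generic $(r-1)$-identifiability, as one sees by adding a general summand. It therefore suffices to treat the rank $s=\underline{r}$ under the assumption
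\begin{equation}\label{eq:range}
a<s\le u-m-1,\qquad se<au\le(s+1)e.
\end{equation}

Let $se-\delta$ be the maximal dimension of $\T_{x_1}+\cdots+\T_{x_s}$, attained on the open set $O\subset\Var{S}^s$. Consider the vector bundle
\[
\Var{I}=\{(x_1,\ldots,x_s,f)\in O\times(A\otimes U)^*\mid f(\T_{x_i})=0\text{ for all }i\}
\]
over $O$. It has positive rank, and $\dim\Var{I}=\Pi-s+\delta$. Put $\Sing f=\{x\in\Var{S}\mid f(\T_x)=0\}$. The fiber of $\Var{I}$ over $f$ is open in $(\Sing f)^s$. Hence, at a general point of $\Var{I}$, each $x_i$ is a general point of a unique irreducible component $\Gamma_i$ of $\Sing f$. We call $\bigcup\Gamma_i$ the \emph{contact locus}. Since $\Var{I}$ is irreducible and invariant under permutations of the points, all $\Gamma_i$ have the same dimension $\gamma$ and the same multidegree. The next statement goes back to \cite{CC}.

\begin{lemma}\label{lem:span}
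There is a subspace $\Lambda\subset A\otimes U$ of dimension $s(\gamma+1)-\delta$, depending rationally and equivariantly on $f$ alone, such that $\Gamma_i\subset\Pj\Lambda$ for all $i$.
\end{lemma}
\begin{proof}
The closure $\Phi$ of the image of $\Var{I}$ in $(A\otimes U)^*$ has dimension $\Pi-s+\delta-s\gamma$. Let $\Lambda$ be the annihilator of its tangent space at $f$. By generic smoothness, every tangent vector $\dot f$ lifts to $\Var{I}$. Differentiating $f(x_i)=0$ gives $\dot f(x_i)=-f(\dot x_i)=0$. Thus $\Lambda$ contains the general point $x_i$ of $\Gamma_i$.
\end{proof}

\begin{proposition}\label{prop:criterion}
If the $\Gamma_i$ are linear spaces, then the format is generically $s$-identifiable.
\end{proposition}
\begin{proof}
There is an index $k$ such that $\Gamma_i=\Pj(L_i\otimes p_i)$, where $L_i\subset V_k$ and the $p_i$ are general points of the Segre variety of the other factors. That variety has codimension $\Pi/n_k+n_k-e-1\ge u-m-1\ge s$. In particular the $p_i$ are independent, so Lemma \ref{lem:span} gives $\delta=0$ and $\Lambda=\bigoplus L_i\otimes p_i$. By the trisecant lemma, $\Pj\Lambda\cap\Var{S}=\bigcup\Gamma_i$.

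As $\delta=0$, the addition map is generically finite, so every decomposition of a general tensor $\mathfrak{A}$ of rank $s$ is a general point of its source. By Terracini's lemma, two such decompositions $(x_i)$ and $(x_i')$ have the same span of tangent spaces. For a general $f$ vanishing on that span, both give general points of $\Var{I}$. Hence all $x_i$ and $x_i'$ lie in the same $\Lambda$. Both families must then consist of the $s$ components of $\mathfrak{A}$ in $\bigoplus L_i\otimes p_i$.
\end{proof}

\section{Independence of tangent spaces in smaller ranks}\label{sec:independence}
Let $j\ge5$ be the largest index with $\Pi_j\ge7$. Write $Y=Y'\times Y''$ and $U=U'\otimes U''$, where $Y''=\Var{S}_j$ and $Y'$ is the Segre variety of $V_2\otimes\cdots\otimes V_{j-1}$. Let $m',m'',u',u''$ be the dimensions of $Y',Y'',U',U''$.

\begin{lemma}\label{lem:numbers}
We have $z\ge14$, $m\ge15$, $3\le m''\le m/3$, and $u''m'\ge4m+10$. Furthermore,
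\begin{equation}\label{eq:numbers}
\frac{(a-1)u'}{e}\ge\max\{13m,\,5bz\},\qquad u'\ge9mz,\qquad s\ge\frac{(a-1)u}{e}\ge6mz.
\end{equation}
\end{lemma}
\begin{proof}
The lower bounds for $z,m,m''$ follow from $\Sigma_k\ge\log_2\Pi_k$. Note that $u''\le6n_j$. If $j=5$, then $n_5\ge683$ and $m'\ge3(n_5-1)\ge2(n_5+4)\ge2m''$. If $j\ge6$, then $m'\ge4(n_j-1)\ge2m''$, unless $Y''$ has format $(2,2,2)$ or $(3,3,2)$, in which case $m''\le5$. So $m''\le m/3$, and $u''m'\ge14m/3\ge4m+10$.

Put $\chi=\Sigma_5/n_5$. Then
\[
z\le(\chi+2)n_3,\qquad m\le(\chi+3)b,\qquad e\le(2\chi+5)(a-1).
\]
Since $n\ge4^{(n-1)/n}$ for integers $n\ge2$, we have $\Pi_5\ge\max\{4^6,4^\chi\}$. Hence $\Pi_5/P(\chi)\ge4096/P(6)$ whenever $P$ is a product of at most three of the linear factors above. Also $n_4/u''\ge1/6$ and $n_3n_4/u''\ge1/2$, because $u''=8$ if $n_5=2$. As $u'=bn_3n_4\Pi_5/u''$, the quotients
\[
\frac{(a-1)u'}{em},\qquad\frac{(a-1)u'}{ebz},\qquad\frac{u'}{mz},\qquad\frac{(a-1)u}{emz}
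\]
are at least $\frac{4096}{306}$, $\frac{4096}{816}$, $\frac{4096}{432}$, and $\frac{8192}{1224}$, respectively. Finally, $s\ge au/e-1\ge(a-1)u/e$ by \eqref{eq:range}.
\end{proof}

In the next two lemmas, $X=\Pj\C^n\times Z$, where $Z$ is a Segre variety of dimension $\zeta$ spanning a vector space $C$ of dimension $c$. We call $\vect{e}_k\otimes C$ the $k$th \emph{layer}. Let $\nu(X)$ be the largest number of independent general tangent spaces of $X$. The first case of the following lemma is the splitting argument of \cite{AOP}.

\begin{lemma}\label{lem:split}
Let $p\le n\ell$ and $\ell\zeta+p\le c$. Assume that $\nu(Z)\ge\ell$, or that $C$ has exactly two factors, both of dimension at least $2\ell$. Then $\nu(X)\ge p$.
\end{lemma}
\begin{proof}
Write $p=\sum\ell_k$ with $\ell_k\le\ell$. In the first case, take $\ell_k$ general points on $\vect{e}_k\times Z$. The sum of their tangent spaces splits along the layers. Layer $k$ receives $\ell_k$ tangent spaces of $Z$ and $p-\ell_k$ general points, and these are independent.

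In the second case, take the points of the $k$th group to be $(\vect{e}_k+\varepsilon\lambda_i\vect{e}_{k+1})\otimes v_i\otimes v_i'$, with distinct scalars $\lambda_i$ and $k$ read modulo $n$. As $\varepsilon\to0$, the limit of the sum of the tangent spaces contains the vectors of the first case. It also contains $\vect{e}_{k+1}\otimes v_i\otimes v'_{i'}$ for all $i,i'$ in group $k$. So layer $k+1$ receives a sum of tangent spaces of dimension $\ell_{k+1}(\zeta+2-\ell_{k+1})$, a block of dimension $\ell_k^2$ independent of it, and $p-\ell_k-\ell_{k+1}$ general points. The total count is
\[
\ell_{k+1}\zeta+p-\ell_{k+1}(\ell_{k+1}-1)+\ell_k(\ell_k-1).
\]
Because $\zeta\ge2\ell$, this is at most $\ell\zeta+p\le c$, so these spaces are independent. Summing over $k$ gives $p(\zeta+n)$.
\end{proof}

\begin{lemma}\label{lem:nondef}
Let $X$ have $l\ge3$ factors, of dimensions $n\ge n'\ge n''\ge\cdots$, and let $D\ge\max\{8,\dim X+n\}$. Assume that
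\[
\text{\textup{(i)} } D\ge\dim X+2n-1\qquad\text{or}\qquad\text{\textup{(ii)} } c/n'\ge(l-1)(l+2).
\]
Then $\ell=\lceil c/D\rceil$ and $p=\lceil nc/D\rceil$ satisfy $\ell\zeta+p\le c$, and $\nu(X)\ge p$.
\end{lemma}
\begin{proof}
For the inequality it is enough to show that $\ell\zeta+nc/D\le c$. If $c\le D$, both terms are at most $c/2$. If $c>D\ge2\zeta+n$, use $\ell\le2c/D$. In all cases it suffices to have
\[
c\ge\frac{\zeta D}{D-\zeta-n}.
\]
The right side is at most $\zeta(\zeta+2n-1)/(n-1)\le(l-1)n'(l+2)$, which settles (ii). Under (i) we may assume $2\zeta+n>D$, so that $\zeta\ge\max\{4,2n-1\}$. Put $y=\zeta/(n-1)$. By concavity of the logarithm $c\ge n^y$, and it suffices to prove
\[
2n^y\ge y\bigl(y(n-1)+3n-2\bigr).
\]
This holds for $(n,y)=(2,4)$, $(3,\frac52)$, and $(n,2)$ with $n\ge4$. It persists for larger $y$, since the logarithmic derivative of the right side is at most $\frac1y+\frac1{y+3}\le\log n$.

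Now apply Lemma \ref{lem:split}. If $l\ge4$, then $Z$ satisfies (i) with the same $D$, so $\nu(Z)\ge\ell$ by induction. If $l=3$, then $D\ge3n'+n''-3$. Thus $\ell=1$ for $n''=2$, and $\ell\le\lceil n''/3\rceil$ otherwise. In both cases $2\ell\le n''$.
\end{proof}

\begin{lemma}\label{lem:slice}
If $p\le u'/e+10$ or $p\le8z$, then $\nu(Y')\ge p$.
\end{lemma}
\begin{proof}
Since $e=(m+1)+(a-1)$ and $\frac{10}{13}+\frac15<1$, the inequalities \eqref{eq:numbers} give
\begin{equation}\label{eq:room}
\frac{u'}{e}(m+1)+10m+bz\le u'.
\end{equation}
Together with $u'\ge9mz$, this shows that $p(m'+1)+bz\le u'$ in both cases. Write $Y'=\Pj B\times Z$ and $\ell=\lceil p/b\rceil$. Then $\ell\zeta+p\le c$ and $\ell\le\lceil c/(m'+1)\rceil$.

If $j=5$, then $Z$ has two factors, $n_4\ge683$, and $\ell\le\max\{n_4/3+2,32\}$, so Lemma \ref{lem:split} applies. Let $j\ge6$ and $P=n_5\cdots n_{j-1}$. From $6n_jP\ge4096$ we get $P\ge682^{(j-5)/(j-4)}$, and also $P\ge2^{j-5}$. So $P\ge26$ for $j\le7$, $P\ge133$ for $j\ge8$, and in all cases $P\ge(j-4)(j-1)$. Lemma \ref{lem:nondef}(ii), applied to $Z$ with $D=m'+1$, gives $\nu(Z)\ge\ell$, and Lemma \ref{lem:split} applies again.
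\end{proof}

From now on, put $t=\lfloor s/a\rfloor$, so that $1\le t<u/e$.

\begin{lemma}\label{lem:triple}
For general points of $Y$, the spaces $\T^2_{y_0},\T_{y_1},\ldots,\T_{y_{t+1}}$ are independent.
\end{lemma}
\begin{proof}
Let $D=m+1$, $\mu=(a-1)u/(2eD)$, and $p_k=\lceil\Pi_k/D\rceil$. By \eqref{eq:numbers}, $\mu\ge3z-3$. Lemma \ref{lem:nondef}, in case (ii) for $k=3$ and case (i) otherwise, gives
\begin{equation}\label{eq:tails}
\nu(\Var{S}_k)\ge p_k,\qquad p_{k+1}\Sigma_{k+1}+p_k\le\Pi_{k+1}\qquad(3\le k\le d-2).
\end{equation}
If $b>2z$, the same lemma gives $\nu(\Var{S}_3)\ge\lceil\Pi_3/(z+n_3)\rceil\ge p_3+1$, because $z+n_3\le2z$, $D>3z$, and $\Pi_3\ge6z$. Set $\ell_k=p_k-1$, except that $\ell_3=p_3$ if $b>2z$.

Let $i=\max\{3,d-4\}$. The product $n_2\cdots n_{i-1}$ is at least $16$ if $d\le7$, and at least $\max\{64,2^{d-6}\}$ otherwise. So it is at least $2(d+1)\ge2e/(a-1)$, whence $\Pi_i/D\le\mu$. Let $o_k$ be the dimension of a second osculating space of $\Var{S}_k$. Then $o_k\le1+\Sigma_k^2$. Moreover, $o_k\le\Pi_k/2$ for $3\le k\le i$, because $\Var{S}_k$ has either at least five factors or three factors of dimension at least $64$.

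Define $r_2=t+1$ and $r_{k+1}=\max\{0,r_k-(n_k-1)\ell_{k+1}\}$, and put $\Delta_k=\Pi_k/D-r_k$. Then $\Delta_2>2\mu-1$. If $r_{k+1}>0$, then
\[
\Delta_{k+1}=\Delta_k+(n_k-1)(\ell_{k+1}-\Pi_{k+1}/D).
\]
The total decrease up to index $i$ is at most $(2z-1)+(z-\Sigma_i)\le3z-6$. So $\Delta_k>\mu$ whenever $k\le i$ and $r_k>0$. It follows that $r_i=0$.

We show by descending induction on $k\le i$ that one second osculating space and $r_k$ general tangent spaces of $\Var{S}_k$ are independent. Let $r_k>0$. Put the osculating point and $r_{k+1}$ other points in the first layer, and at most $\ell_{k+1}$ points in each other layer. The osculating space contributes one tangent space of $\Var{S}_{k+1}$ to each other layer, and $\nu(\Var{S}_{k+1})\ge\ell_{k+1}+1$. As in Lemma \ref{lem:split}, it remains to check that
\[
(\ell_{k+1}+1)\Sigma_{k+1}+r_k+1\le\Pi_{k+1},\qquad o_{k+1}+r_{k+1}\Sigma_{k+1}+r_k\le\Pi_{k+1}.
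\]
The first inequality follows from \eqref{eq:tails} if $k\ge3$, and from $\Delta_2\ge2z+1$ if $k=2$. If $r_{k+1}>0$, then $\Delta_{k+1}\ge\Sigma_{k+1}$, so the left side of the second is at most $(\Sigma_{k+1}+n_k)\Pi_{k+1}/D\le\Pi_{k+1}$. If $r_{k+1}=0$, use $o_{k+1}\le\Pi_{k+1}/2$ and $r_k\le\lceil\Pi_{k+1}/2\rceil$. The last bound holds because $D\ge2n_k$ for $k\ge3$, and $t<u/e<\Pi_3/2$ for $k=2$.
\end{proof}

\section{General position of the projected tangent spaces}\label{sec:position}
Let $y_1,\ldots,y_s\in Y$ be general. Put
\[
W=U/\langle y_1,\ldots,y_s\rangle,\qquad w=\dim W=tm+\omega,
\]
and let $E_i\subset W$ be the image of $\T_{y_i}$. By \eqref{eq:range} we have $sm<aw\le sm+e$, so
\begin{equation}\label{eq:omega}
(s-at)m<a\omega,\qquad1\le\omega\le m+1.
\end{equation}
By Lemma \ref{lem:triple}, each $E_i$ has dimension $m$ and any $t$ of them are independent. We show that somewhat larger collections still behave like general subspaces. The estimates rest on the Schubert calculus count familiar from general representations of quivers \cite{Schofield}. For a fixed subspace $W'$ of codimension $q$ in a vector space, the subspaces $E$ of dimension $n$ with $\dim(E\cap W')\ge h$ have codimension at least $h(q-n+h)$ in their Grassmannian.

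\subsection{A special configuration}\label{sec:special}
Let $t'=\max\{0,t-3\}$ and $\bar w=w-t'm$. Let $k\ge1$ satisfy $\bar w+k\le4m+10$. Call $t'$ of the $s$ points \emph{double}, $k$ others \emph{marked}, and the rest \emph{simple}. Let $(\vect{e}_\kappa)$ be the basis of $U''$ consisting of coordinate tensors, and let $\vect{1}\in Y''$ be the tensor whose entries all equal $1$.

Take general double points on the slices $Y'\times\vect{e}_\kappa$, at most $p_0=\lceil t'/u''\rceil\le u'/e+1$ on each. Their tangent spaces span $\bigoplus L_\kappa\otimes\vect{e}_\kappa$, where $L_\kappa\subset U'$ is spanned by at most $p_0$ tangent spaces and at most $m''p_0$ further general points of $Y'$. These generators are independent, and they remain so when nine more general tangent spaces are added. This follows from Lemma \ref{lem:slice} and from $p_0(m+1)+9(m'+1)\le u'$, a consequence of \eqref{eq:room} and $m'\le m-3$.

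Choose integers $0\le w_\kappa\le m'$ with sum $\bar w+k$, which is possible by Lemma \ref{lem:numbers}. Put $u'-\dim L_\kappa-w_\kappa$ simple points on the slice $\kappa$; their total number is $s-t'-k$, as required. The projection of $Y'$ from $L_\kappa$ is irreducible and nondegenerate, of dimension $m'\ge w_\kappa$. So a general linear space of codimension $w_\kappa$ is spanned by projected points of $Y'$. We may therefore choose the simple points so that the linear forms vanishing on them and on the tangent spaces at the double points have a basis
\begin{equation}\label{eq:basis}
g_{\kappa,r}\otimes\vect{e}_\kappa^*\qquad(1\le r\le w_\kappa),\qquad g_{\kappa,r}\in L_\kappa^\perp\text{ general}.
\end{equation}
The marked points are taken of the form $y_i=y_i'\otimes\vect{1}$, $i=1,\ldots,k$, with the $y_i'\in Y'$ fixed before the forms $g_{\kappa,r}$ are chosen.

We will consider subspaces $Q\subset U^*$ of given dimension that vanish on all $s$ points and on the tangent spaces at the double points, and whose restrictions to the tangent spaces at the marked points satisfy upper bounds on the rank. The existence of $Q$ is a closed condition on $Y^s$. If it holds for general points, it holds in the special configuration.

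\subsection{Two estimates}
\begin{proposition}\label{prop:position}
Let $k_0=3\min\{t,3\}$ and $k=\lambda k_0$, where $\lambda$ is a positive integer. Assume that $\lambda=1$, or that $t=1$ and $k\le\min\{8z,2m+9\}$. Let $\overline W$ be the quotient of $W$ by $t'$ of the $E_i$. Suppose that $W'\subset\overline W$, of dimension $w'$ and codimension $q$, meets the images of $k$ other $E_i$ in dimension at least $h$. If $q>m-h$, then
\[
w'q\ge(q-m+h)\bigl(kh-(\lambda-1)w'\bigr).
\]
\end{proposition}
\begin{proof}
We pass to the special configuration with general $y_i'$, taking for $Q$ the annihilator of $W'$. Let $K$ be the set of the $m''+1$ multi-indices $\kappa$ that differ from $(1,\ldots,1)$ in at most one place. The space $\T_{\vect{1}}\subset U''$ projects isomorphically onto the coordinates in $K$. Since $k_0\le m'$ and $k_0m''\le\bar w$, we can take $w_\kappa\ge k_0$ for all $\kappa\in K$.

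The $k$ spaces $\T_{y_i'}$ are independent modulo each $L_\kappa$; for $\lambda>1$ this is Lemma \ref{lem:slice}. So the forms \eqref{eq:basis} define a general linear map $\bigoplus\T_{y_i'}\otimes\vect{1}\to\C^{\bar w+k}$. Let $\vect{v}_i$ be the image of $y_i$, so that $\overline W=\C^{\bar w+k}/\langle\vect{v}_1,\ldots,\vect{v}_k\rangle$. For $\tau\in\T_{\vect{1}}$, the image of $y_i'\otimes\tau$ has coordinates $(\vect{v}_i)_{\kappa,r}\tau_\kappa$. Hence the image $E_i''\subset\overline W$ of $y_i'\otimes\T_{\vect{1}}$ depends only on $\vect{v}_1,\ldots,\vect{v}_k$.

Any $k_0$ of the $E_i''$ are independent and of dimension $m''$. For the first $k_0$, this is seen by specializing $\vect{v}_i$ to the indicator vector of $K\times\{i\}$ for $i\le k_0$, leaving the other $\vect{v}_i$ general. Once the $\vect{v}_i$ are fixed, the images $\overline E_i$ of the marked tangent spaces form a general tuple of $m$-dimensional subspaces with $E_i''\subset\overline E_i$.

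Let $\Var{P}=\mathrm{GL}(\overline W)\times\prod_i\Gr(m',\overline W/E_i'')$ parametrize all translates of these flags. Fix $W'$. We bound the codimension of the locus in $\Var{P}$ where $W'$ meets each translated $\overline E_i$ in dimension at least $h$. The first $k_0$ spaces $E_i''$ form an open orbit in the product of their Grassmannians. So the map to $\Gr(m,\overline W)^{k_0}$ recording the first $k_0$ spaces $\overline E_i$ is smooth, and these impose at least $k_0h(q-m+h)$ conditions.

For $i>k_0$, stratify by the dimension $h_i''$ of the intersection of $W'$ with the translated $E_i''$. Working modulo that space, the choice of $\overline E_i$ imposes at least $(h-h_i'')(q-m+h)$ further conditions. Any $k_0$ of the $h_i''$ have sum at most $w'$. The codimension is thus at least the right side of the asserted inequality. It is at most $w'q$, because these loci cover $\Var{P}$ as $W'$ ranges over its Grassmannian.
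\end{proof}

Near the unbalanced range we need many more marked points. Write $y_i=\beta_i\otimes z_i$ with $\beta_i\in B$, and let $E_i^B\subset E_i$ be the image of $B\otimes z_i$.

\begin{proposition}\label{prop:curve}
Let $t=1$, $m>4z\omega$, and $k=\lceil3m/\omega\rceil$. Let $g\ge1$, and let $W'\subset W$ have dimension $w'$ and codimension $q$. Suppose that, for each of $k$ indices $i$,
\[
\dim(W'\cap E_i^B)\ge g\qquad\text{or}\qquad\dim(W'\cap E_i)\ge g+z-1.
\]
Then $w'q\ge kg(q-b+g)$.
\end{proposition}
\begin{proof}
Both alternatives are rank bounds for $Q=W'^\perp$, and $w+k\le4m+1$. So we may again use the special configuration. Write $Y'=\Pj B\times Z$ and $c=u'/b$. The Segre variety $Z$ contains a rational normal curve $R$ of degree $c-1$: take monomial curves in the factors, with exponents whose sums run once through $0,\ldots,c-1$. Choose $y_i'=\beta_i\otimes p_i$ with distinct $p_i\in R$ and with the $\beta_i$ evenly distributed over the coordinate vectors of $B$.

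The forms on $U'$ that vanish at the $y_i'$ are the sections of
\[
\Var{F}=\ker\Bigl(B^*\otimes\Var{O}_R(c-1)\to\bigoplus_i\C_{p_i}\Bigr).
\]
This bundle on $R\cong\Pj^1$ has rank $b$ and degree $u'-b-k$. It is \emph{balanced}, that is, the degrees of its summands differ by at most one. Since $k(\omega+z)+b\le5m+3mz\le u'$ and $w-b=\omega+z-1$, we have
\begin{equation}\label{eq:degree}
\deg\Var{F}\ge(k-1)(w-b).
\end{equation}
Here $L_\kappa=0$. By \eqref{eq:basis}, restriction to $Y'\times\vect{1}$ is therefore a general linear map $W^*\to H^0(\Var{F})$. It gives a general surjection $W^*\otimes\Var{O}_R\to\Var{F}$, with kernel $\Var{M}$, say.

The morphisms of given degree from $\Pj^1$ to a Grassmannian form a smooth irreducible variety \cite{Stromme}. Those with balanced quotient bundle, and those with balanced subbundle, form nonempty open subsets. Hence our surjection defines a general morphism, and $\Var{M}$ is balanced. By \eqref{eq:degree}, $H^1(\Var{M}^*\otimes\Var{F}(-\sum p_i))=0$. So evaluation at the $p_i$ is dominant, and the subspaces $\Var{F}_{p_i}^*\subset W$ form a general point of $\Gr(b,W)^k$.

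The $b$ coordinates of $W^*\to\Var{F}_{p_i}$ are given by $b-1$ tangent directions at $y_i$ along $B$, and the direction along $R$. Under either hypothesis, $Q\to\Var{F}_{p_i}$ therefore has rank at most $b-g$. Thus a subspace of dimension $w'$ meets $k$ general $b$-dimensional subspaces in dimension at least $g$. The Schubert count gives the inequality.
\end{proof}

\section{An expansion property for nonlinear contact loci}\label{sec:expansion}
In this section and the next we assume, aiming at a contradiction, that the $\Gamma_i$ are not linear. Write $x_i=\alpha_i\otimes y_i$ and
\[
h=\dim\pr(\Gamma_i),\qquad\rho=m-h.
\]
The number $h$ does not depend on $i$, by symmetry. For $y\in\pr(\Gamma_i)$, the form $f$ vanishes on $A\otimes y$, so the fiber of $\Sing f$ over $y$ is the projectivization of $A_y=\{\alpha\mid f(\alpha\otimes\T_y)=0\}$. Hence $\Gamma_i$ is generically a projective bundle over $\pr(\Gamma_i)$. Since $f$ also vanishes on $A\otimes v$ for every $v$ tangent to $\pr(\Gamma_i)$, for general $y$ we have
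\begin{equation}\label{eq:fiber}
\dim A_y=\gamma+1-h\ge a-\rho.
\end{equation}
Nonlinearity gives $h\ge1$, and $f\ne0$ gives $\rho\ge1$.

Let $\phi(p,h')$ be the least dimension of $\sum_{i\in P}F_i$, over all sets $P$ of $p$ indices and all subspaces $F_i\subset E_i$ of dimension $h'$. For $p\ge t$ we have $\phi(p,h')\ge th'$.

\begin{lemma}\label{lem:upper}
For $t\le p\le s$,
\[
\Bigl(a-\frac{s\rho}{s-p+1}\Bigr)\bigl(\phi(p,h)-th\bigr)<\frac{a\omega h}{m}.
\]
Moreover, the span of $\bigcup\pr(\Gamma_i)$ in $U$ has dimension at most $s+sh/(a-\rho)$ if $a>\rho$.
\end{lemma}
\begin{proof}
Put $A_i=A_{y_i}$, and let $F_i\subset E_i$ be the image of the tangent space of $\pr(\Gamma_i)$ at $y_i$. Since $\Lambda\supset\bigoplus A_i\otimes y_i$, the image $\overline\Lambda$ of $\Lambda$ in $A\otimes W$ has dimension at most $sh$. Differentiating along $\Gamma_i$ shows that $\overline\Lambda\supset A_i\otimes F_i$.

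The existence of subspaces $\overline\Lambda$, $A_i\ni\alpha_i$, and $F_i$ with these dimensions and inclusions is a closed condition on the $\alpha_i$. Specialize the $\alpha_i$ to coordinate vectors, using each at least $t$ times. By the Borel fixed point theorem, we may assume that $\overline\Lambda=\bigoplus\vect{e}_k\otimes W_k$ and that the $A_i$ are coordinate subspaces. Each $W_k$ contains at least $t$ of the $F_i$. By \eqref{eq:fiber}, there are at most $s\rho$ pairs $(i,k)$ with $\vect{e}_k\notin A_i$. So at most $s\rho/(s-p+1)$ of the $W_k$ contain fewer than $p$ of the $F_i$. The first claim now follows from
\[
\sum_k(\dim W_k-th)\le(s-at)h<a\omega h/m.
\]

Let $U_\Gamma$ be the span in the second claim. A general projection $A\to A'$ with $\dim A'=\gamma+1-h$ maps the general $A_y$ onto $A'$. So the image of $\Lambda$ contains $A'\otimes U_\Gamma$, and $(\gamma+1-h)\dim U_\Gamma\le s(\gamma+1)$. Now use \eqref{eq:fiber}.
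\end{proof}

\begin{proposition}\label{prop:tone}
We have $t\ge2$.
\end{proposition}
\begin{proof}
Suppose that $t=1$, and put $\xi=m/\omega\ge15/16$. By \eqref{eq:numbers}, $a>s/2\ge42m$. Let $k\le3m$, $w'=\phi(k,h)$, and $q=w-w'$. Lemma \ref{lem:upper} gives $(1-\frac{\rho}{40m})(w'-h)<h/\xi$. As $q-\rho=\omega-(w'-h)$, it follows that $q-\rho>\frac{39}{40}\rho/\xi$, and
\begin{equation}\label{eq:tone}
\frac{w'}{h}<1+\frac{1.03}{\xi},\qquad\frac{q}{q-\rho}<1+1.03\,\xi.
\end{equation}

\emph{Case 1: $\xi\le4z$.} Take $\lambda=\lfloor0.6\,\xi\rfloor+3$ and $k=3\lambda\le\min\{8z,2m+9\}$. Proposition \ref{prop:position} gives $q/(q-\rho)\ge1+\lambda(3h/w'-1)$. With \eqref{eq:tone} and $\lambda>0.6\,\xi+2$, this yields
\[
(0.6\,\xi+2)(2\xi-1.03)<1.03\,\xi(\xi+1.03),
\]
that is, $0.17\,\xi^2+2.3211\,\xi<2.06$. This is false for $\xi\ge15/16$.

\emph{Case 2: $\xi>4z$ and $h\ge2z$.} Apply Proposition \ref{prop:curve} with $k=\lceil3\xi\rceil$ and $g=h-z+1>h/2$, so that $q-b+g=q-\rho$. By \eqref{eq:tone}, $3\xi<2(1+1.03/\xi)(1+1.03\,\xi)$, which is false for $\xi>56$.

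\emph{Case 3: $\xi>4z$ and $h<2z$.} By \eqref{eq:omega}, $s-a<a/(4z)$, so $a>5mz$ and $s/(a-m)<1+1/(2z)$. Lemma \ref{lem:upper} gives $\dim U_\Gamma\le s+h$. Choose a subspace $U^+$ of dimension $s+1$ with $\langle y_1,\ldots,y_s\rangle\subset U^+\subset U_\Gamma$. It has codimension less than $h$ in $U_\Gamma$, so $Y\cap\Pj U^+$ contains an irreducible curve through each $y_i$.

Let such a curve have degree $n$. The hyperplane $\Pj\langle y_1,\ldots,y_s\rangle$ of $\Pj U^+$ meets $Y$ exactly in the reduced points $y_i$, by the trisecant lemma and because $\dim E_i=m$. So the curve passes through $n$ of these points and spans $\Pj^n$. It is thus a rational normal curve. Suppose that $n\ge2$. Its degree is at least $\min\{n,b\}-1$ in the factor $B$ and at least $1$ in each of the other $d-2$ factors, so $n>b$. Parametrized rational curves of degree $n$ in $Y$ depend on at most $m+bn$ parameters. Passing through $n$ general points therefore requires $nm\le m+bn+n-3$, that is, $n(z-2)\le b+z-4$. This contradicts $n>b$.

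So all these curves are lines, and they have the same one-dimensional image $W'$ in $W$. Each line moves in a single factor of $Y$. At most one of the points $y_i$ can carry a line moving in a factor other than $B$. Indeed, the linear spaces of $Y$ through two of the $y_i$ along such factors are independent of each other and of the remaining $s-2$ points, since $2(n_3-1)\le m<w$. Hence $W'\subset E_i^B$ for at least $s-1$ indices. Proposition \ref{prop:curve} with $g=1$ gives $w-1\ge k(w-b)\ge k\omega\ge3m$, contradicting $w=m+\omega$.
\end{proof}

\begin{proposition}\label{prop:expansion}
For $1\le h'\le h$, we have $\phi(t+6,h')>(t+1)h'$.
\end{proposition}
\begin{proof}
We use Proposition \ref{prop:position} with $\lambda=1$. First let $t=2$. In that proposition, with $h'$ in place of $h$, the bound $w'\le3h'$ forces $q\le2(m-h')$. Therefore
\[
\phi(6,h')-2h'\ge\min\{h'+1,\omega\}.
\]
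If $h\ge\omega$, Lemma \ref{lem:upper} gives $a-2\rho<ah/m$, so $a<2m$. This is impossible since $a>s/3$. Thus $h<\omega$, and the claim follows.

Now let $t\ge3$. Given $t+6$ subspaces $F_i\subset E_i$ of dimension $h'$, divide by $t-3$ of the corresponding $E_i$. This lowers $\dim\sum F_i$ by at least $(t-3)h'$, and it is injective on each of the other nine $F_i$. For the image of $\sum F_i$, the bound $w'\le4h'$ forces $q\le\frac95(m-h')$. As $\bar w=3m+\omega$, we obtain
\[
\phi(t+6,h')-th'\ge\min\{h'+1,\ \omega+\tfrac65(m-h')\}.
\]
It thus suffices to exclude the inequality
\begin{equation}\label{eq:large}
h\ge\omega+\tfrac65\rho.
\end{equation}

Assume \eqref{eq:large}. Then $\phi(t+6,h)-th\ge\omega+\frac65\rho$, and Lemma \ref{lem:upper} rearranges to
\[
\frac{a\rho}{m}\bigl(\tfrac65m+\omega\bigr)<\frac{s\rho}{s-t-5}\bigl(\omega+\tfrac65\rho\bigr).
\]
By \eqref{eq:large}, $\omega+\frac65\rho\le\frac5{11}(\frac65m+\omega)$. Hence $a(1-5/s)-1<\frac5{11}m$. As $s>1000$, we get $n_i-1\le a-1<m/2$ for all $i$.

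The form $f(\alpha_i\otimes\cdot)\in U^*$ is singular at $y_i$ and vanishes on $\pr(\Gamma_i)$. So its Hessian at $y_i$ has an isotropic subspace of dimension $h$, and corank at least $h-\rho\ge\omega+1$. These are closed conditions on $[f]$ and the $\alpha_i$. Specialize the $\alpha_i$ to coordinate vectors, using each at least $t$ times, and take a nonzero form $g=f(\vect{e}_k\otimes\cdot)$. After renumbering, $g$ vanishes on $\T_{y_1},\ldots,\T_{y_t}$ and at $y_{t+1},\ldots,y_s$, and its Hessian at $y_1$ has corank greater than $\omega$.

The forms vanishing on $\T_{y_1},\ldots,\T_{y_t}$ make up a space of dimension $s-t+\omega$. By Lemma \ref{lem:triple}, the Hessian at $y_1$ maps this space onto the space of symmetric $m\times m$ matrices with zero diagonal blocks of sizes $n_i-1$, $i\ge2$. As $n_i-1<m/2$, the coordinates can be ordered so that consecutive ones belong to different blocks. Consider the symmetric tridiagonal matrices with zero diagonal and off-diagonal entries $P(1),\ldots,P(m-1)$, where $P$ is a polynomial of degree less than $\omega$. Since $\omega<m$, they form a subspace of dimension $\omega$. A nonzero member has at most $\omega-1$ zeros among these entries, hence corank at most $\omega$.

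So the forms whose Hessian has corank greater than $\omega$ make up a cone of codimension at least $\omega$, that is, of dimension at most $s-t$. The $s-t$ general points $y_{t+1},\ldots,y_s$ cut this cone down to $\{0\}$. This contradicts $g\ne0$.
\end{proof}

\section{Linearity of the contact locus}\label{sec:linearity}
We now contradict the assumption made in section \ref{sec:expansion}. By Proposition \ref{prop:criterion}, this proves Theorem \ref{main}.

\subsection{A symmetric degeneration}
Let $H=\lfloor s/(t+1)\rfloor$, so that $1\le H<a$. Partition $\{1,\ldots,s\}$ into sets $I_1,\ldots,I_a$ with $1\in I_1$, where $|I_k|=t+1$ for $k\le H$, $|I_a|\le t$, and the other sets are empty. The indices in $I_1\cup\cdots\cup I_H$ are called \emph{heavy}, and those in $I_a$ \emph{light}. Let $\Var{Z}\cong Y^s$ be the subvariety of $\Var{S}^s$ where $\alpha_i=\vect{e}_k$ for $i\in I_k$. Let $G$ be the group of permutations of the heavy indices that permute the sets $I_1,\ldots,I_H$, acting at the same time on $\vect{e}_1,\ldots,\vect{e}_H$. It preserves $\Var{Z}$ and $\Var{I}$.

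Blow up $\Var{Z}$. The bundle $\Var{I}$ extends, as a subbundle of the trivial bundle, to an invariant open set meeting the exceptional divisor. This gives a smooth birational model of $\Var{I}$ with an irreducible $G$-invariant divisor $\Var{E}$ dominating $\Var{Z}$. The space $\Lambda$ and the cycles $\Gamma_i$ and $\pr(\Gamma_i)$ define equivariant rational maps to a Grassmannian and to Chow varieties. These maps are defined at a general point of $\Var{E}$.

From now on, $\Lambda$ and $\Gamma_i$ denote the limit space and the supports of the limit cycles at such a point. The $y_i$ are still general, and $\dim\Lambda\le s(\gamma+1)$. The set $\Gamma_i\subset\Pj\Lambda\cap\Var{S}$ contains $x_i$ and has pure dimension $\gamma$. Its projection $\pr(\Gamma_i)$ has pure dimension $h$. Any constructible property of a general point of $\Var{E}$ also holds for its $G$-translates; we refer to this as \emph{symmetry}.

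A nonlinear variety has nonzero second fundamental form at a general point. Applying this before passing to the limit, and using semicontinuity, we get
\begin{equation}\label{eq:second}
\dim\bigl(\Lambda\cap(A\otimes\T^2_{y_1})\bigr)\ge\gamma+2.
\end{equation}

Let $A^k=\langle\vect{e}_1,\ldots,\vect{e}_k\rangle$ and $X^k=\Pj A^k\times Y$. The $k$th \emph{level} of $\Lambda$ is the image $\Lambda_k\subset U$ of $\Lambda\cap(A^k\otimes U)$ in $(A^k/A^{k-1})\otimes U$. Let $\delta_{ik}$ be the local dimension of $\Pj\Lambda_k\cap Y$ at $y_i$, with $\delta_{ik}=-1$ if $y_i\notin\Lambda_k$. Then
\[
\sum_k\dim\Lambda_k=\dim\Lambda,\qquad\dim(\Lambda_k\cap\T_{y_i})\ge\delta_{ik}+1.
\]

\begin{lemma}\label{lem:levels}
Let $C\subset\Pj\Lambda\cap X^k$ be closed, irreducible, and not contained in $X^{k-1}$. Then $\pr(C)\subset\Pj\Lambda_l$ for at least $\dim C-\dim\pr(C)+1$ indices $l\le k$, including $l=k$.
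\end{lemma}
\begin{proof}
For general $y\in\pr(C)$, the fiber of $C$ over $y$ spans a space $L\otimes y\subset\Lambda$, where $L\not\subset A^{k-1}$ and $\dim L\ge\dim C-\dim\pr(C)+1$. We have $y\in\Lambda_l$ for each of the $\dim L$ indices $l$ with $L\cap A^l\ne L\cap A^{l-1}$. This set of indices is constant on a dense subset of $\pr(C)$.
\end{proof}

\begin{lemma}\label{lem:distribution}
There are integers $0\le h_1\le\cdots\le h_a\le h$ and, for each $i$, an integer $0\le\eta_i\le h$ and a set $J_i$ of $\gamma+1-\eta_i$ levels, with the following properties.
\begin{enumerate}
\item If $l\in J_i$, then $y_i\in\Lambda_l$. If $i\in I_k$, then $k\in J_i$ and $\delta_{ik}\ge\eta_i$.
\item If $i\in I_k$ is heavy, then $\eta_i=h_k$.
\item If $i$ is heavy, or if $a=2$, then $\delta_{il}\ge h_l$ for all $l\in J_i$ with $l\le H$. For heavy $i$ this also holds for $l\in J_i$ with $l>H$.
\end{enumerate}
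\end{lemma}
\begin{proof}
Let $C_a$ be a component of $\Gamma_1$ through $x_1$. Successively, let $C_{l-1}$ be a component of $C_l\cap X^{l-1}$ through $x_1$. Put $\gamma_l=\dim C_l$ and $h_l=\dim\pr(C_l)$. Call $l\ge2$ a \emph{jump} if $C_l\not\subset X^{l-1}$. Since $X^{l-1}$ is a Cartier divisor on $X^l$, there are exactly $\gamma-\gamma_k$ jumps greater than $k$.

Let $i\in I_k$ be heavy. Take an element of $G$ that sends $1$ to $i$, exchanges $I_1$ and $I_k$, and fixes all other indices. It preserves $X^l$ for $l\ge k$. By symmetry, for each $l\ge k$ there is an irreducible $C^i_l\subset\Gamma_i\cap X^l$ through $x_i$, of dimension $\gamma_l$ and with projection of dimension $h_l$. It is not contained in $X^{l-1}$ if $l>k$ is a jump. Neither is it for $l=k$, because it contains $x_i$. Let $J_i$ consist of the jumps greater than $k$, and of $\gamma_k-h_k+1$ indices, including $k$, provided by Lemma \ref{lem:levels} for $C^i_k$. That lemma and the monotonicity of the $h_l$ give all claims for $i$.

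For light $i$, apply Lemma \ref{lem:levels} to a component $C$ of $\Gamma_i$ through $x_i$, and put $\eta_i=\dim\pr(C)$. If $a=2$, we refine this choice. Some component $C'$ of $\Gamma_i$ has a projection of dimension $h$ containing $y_i$. If $C'\subset X^1$, then $\delta_{i1}\ge h$, so (3) already holds. Otherwise, use $C'$ in place of $C$.
\end{proof}

\subsection{Counting dimensions level by level}
\begin{proof}[Proof of Theorem \ref{main}]
Let $S_k=\{i\mid k\in J_i\}$, which contains $I_k$. For $i\in I_k$, choose a subspace $\widehat F_i\subset\Lambda_k\cap\T_{y_i}$ of dimension $\eta_i+1$ containing $y_i$. Put
\[
\Lambda_k^0=\langle y_i\mid i\in S_k\rangle+\sum_{i\in I_k}\widehat F_i\subset\Lambda_k,\qquad N_k=|S_k|+\sum_{i\in I_k}\eta_i.
\]
By Lemma \ref{lem:distribution},
\begin{equation}\label{eq:total}
\sum_kN_k=s(\gamma+1)\ge\sum_k\dim\Lambda_k.
\end{equation}

Let $o=\dim\T^2_{y_1}\le1+m+mz$. Call level $k$ \emph{roomy} if $|S_k|+(t+1)m+o\le u$. In a roomy level, Lemma \ref{lem:triple} shows that the spaces
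\begin{equation}\label{eq:roomy}
\T^2_{y_1},\qquad\T_{y_i}\ \ (i\in I_k,\ i\ne1),\qquad\langle y_i\rangle\ \ (i\in S_k\setminus I_k,\ i\ne1)
\end{equation}
are independent. If level $k$ is not roomy, then by \eqref{eq:numbers}
\begin{equation}\label{eq:crowded}
|S_k|>s-m-o\ge\tfrac23s+6.
\end{equation}

\emph{Step 1: $\Lambda_k=\Lambda^0_k$ for all $k$, and each level $k\le H$ is roomy or has $h_k=0$.} We have $\dim\Lambda_k^0=N_k$ if level $k$ is roomy, and also if $k\le H$ and $h_k=0$. The same holds for $k>H$, since any $t$ of the $E_i$ are independent. Consider a remaining level, so that $k\le H$, $h_k\ge1$, and \eqref{eq:crowded} holds. At least $t+6$ indices $i$ have $\delta_{ik}\ge h_k$. For $a\ge3$ this is because $t\le s/3$ and at most $t$ indices are light. For $a=2$ all indices in $S_k$ qualify, and $t\le s/2$. By Proposition \ref{prop:expansion}, the image of $\Lambda_k$ in $W$ has dimension greater than $(t+1)h_k$, so $\dim\Lambda_k>N_k$. By \eqref{eq:total}, no such level exists and equality holds in all the others.

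\emph{Step 2: $\delta_{1k}<h$ for $k>H$.} Otherwise, by symmetry, $\delta_{ik}\ge h$ for every heavy $i$. So the image of $\Lambda_k$ in $W$ has dimension at least $th$. By Step 1 this dimension is $\sum_{i\in I_k}\eta_i\le th$. Thus $k=a$, and $\eta_i=h$ for all light $i$. This image of dimension $th$ then meets all $s$ spaces $E_i$ in dimension at least $h$, contradicting Proposition \ref{prop:expansion}.

\emph{Step 3: every level is roomy.} Some component of $\Gamma_1$ has a projection of dimension $h$ containing $y_1$. By Lemma \ref{lem:levels}, $\delta_{1k}\ge h$ for some $k$, and $k\le H$ by Step 2. By Step 1, a level $k\le H$ is either roomy or spanned by some of the $y_i$. In both cases $\Lambda_k\cap\T_{y_1}$ equals $\widehat F_1$ if $k=1$, and is contained in $\langle y_1\rangle$ otherwise. It follows that $k=1$ and $h_1=h$. Hence $h_l=h\ge1$ for all $l$, and the levels $l\le H$ are roomy by Step 1. For $l>H$, Step 2, symmetry, and Lemma \ref{lem:distribution}(3) show that $S_l$ contains no heavy index. So $|S_l|\le t$, and level $l$ is roomy by \eqref{eq:crowded}.

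By Steps 1 and 3 and the independence of \eqref{eq:roomy}, the space $\Lambda_k\cap\T^2_{y_1}$ equals $\widehat F_1$ for $k=1$, equals $\langle y_1\rangle$ for $k\in J_1\setminus\{1\}$, and is zero otherwise. Therefore
\[
\dim\bigl(\Lambda\cap(A\otimes\T^2_{y_1})\bigr)\le\sum_k\dim(\Lambda_k\cap\T^2_{y_1})=\eta_1+|J_1|=\gamma+1.
\]
This contradicts \eqref{eq:second}. So the contact locus consists of linear spaces, and Proposition \ref{prop:criterion} completes the proof.
\end{proof}

\section{Conclusions}\label{sec:conclusions}
The classification verified in \cite{COV} for at most $15000$ entries also holds whenever $n_5\cdots n_d\ge4096$, and hence for all tensors of order at least $16$. The argument does not assume that the secant variety in question is nondefective. It yields this as a consequence, outside the range \eqref{eq:unbalanced}.

The full conjecture of \cite{BCO} is not settled here. The constant $4096$ was not optimized, but the method has two real limits. First, Lemma \ref{lem:triple} fails for $d\le4$, where a second osculating space of $Y$ meets every tangent space. Second, the construction in section \ref{sec:special} needs $s$ to be a large multiple of $m$. This fails for formats such as $(n,n,2,2,2)$, whose neighbor $(n,n,2,2)$ is a true exception. Formats with two large factors and a small remainder seem to require a sharper general position statement than Proposition \ref{prop:position}.

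\end{document}
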